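\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\pr}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\VPS}{\mathrm{VPS}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title{Canonical forms of tensors of order three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A general tensor has a canonical form when its variety of apolar schemes of minimal length is a single point. Hauenstein, Oeding, Ottaviani and Sommese conjectured that in order three this happens only for the formats $(2,b,b)$ and $(3,4,5)$. We prove their conjecture for every format whose three sides are at least four: a general complex tensor of such a format never has a unique minimal decomposition. The main tool is a sharp bound on the order to which points moving in linear spaces in general position can become linearly dependent.
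\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The search for canonical forms is the oldest part of the theory of powersum varieties. Sylvester found that a general binary form of odd degree, and a general quaternary cubic, have only one shortest expression as a sum of powers. Hilbert added the ternary quintic, and the normal form of Weierstrass and Kronecker plays the same role for pencils of square matrices. For homogeneous forms of degree at least three, Galuppi and Mella~\cite{GM} proved that the classical list is complete.

Gallet, Ranestad and Villamizar~\cite{GRV} extended powersum varieties and apolarity from projective spaces to other varieties, in particular to toric ones. For $X\subseteq\pr^N$ and a general point $y\in\pr^N$, let $r$ be the least number of points of~$X$ whose span contains~$y$. The variety of apolar schemes $\VPS_X(y,r)$ is the closure, in the Hilbert scheme of~$X$, of the set of these $r$-tuples. The first question about it is when it reduces to a point. We study this question for the Segre variety
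\[
X=\pr(A)\times\pr(B)\times\pr(C)\subseteq\pr(A\otimes B\otimes C),
\]
where $A,B,C$ are complex vector spaces of dimensions $2\le a\le b\le c$.

\begin{definition}
The format $(a,b,c)$ is \emph{identifiable} if $\VPS_X([T],r)$ is a single point for a general $T\in A\otimes B\otimes C$. Equivalently, $T$ has only one shortest expression as a sum of tensors of rank one, up to the order of the summands.
\end{definition}

Counting parameters, an identifiable format must be \emph{perfect}:
\begin{equation}\label{eq:perfect}
r\,(a+b+c-2)=abc .
\end{equation}
For $a=2$ the identifiable formats are the square pencils $(2,b,b)$. Hauenstein, Oeding, Ottaviani and Sommese~\cite{HOOS} discovered that $(3,4,5)$ is identifiable too, as is the format $(2,2,2,3)$ of order four. They conjectured that there is no other example, and ruled out a list of small formats by numerical computation. The formats with $c>(a-1)(b-1)$ are classical, see~\cite{BCO}. Mella~\cite{Mel} introduced the Noether--Fano inequalities into the subject, applying them to tangential projections. In this way Casarotti and Mella~\cite{CM} excluded infinite families of Segre--Veronese varieties of higher degree. Much more is known below the generic rank, where uniqueness is the rule, see~\cite{BCO,MM}.

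Our result is the following.

\begin{theorem}\label{thm:main}
If $a,b,c\ge4$, then the format $(a,b,c)$ is not identifiable.
\end{theorem}

So in order three the conjecture holds whenever $a\ne3$. We do not treat the formats $(3,b,c)$, nor tensors of higher order. The proof needs no information on the dimensions of secant varieties of~$X$.

The argument is again of Noether--Fano type, but we apply it to the secant map itself. As in~\cite{BBCC}, we regard $T=\sum x_i\otimes y_i\otimes z_i$ as a subspace of the span of the points $p_i=x_i\otimes y_i$ of $\pr(A)\times\pr(B)$. If the decomposition is unique, then the $p_i$ are algebraic functions of~$T$, and we compute the degree of their Jacobian in two ways. The difficulty comes from the hypersurfaces of tensors along which the $p_i$ become linearly dependent, since these hypersurfaces are unknown. We therefore prove an estimate that holds for every divisorial valuation. Its core is Proposition~\ref{prop:lgp}, which includes the following statement.

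\begin{proposition}\label{prop:intro}
Let $B_1,\dots,B_k\subseteq\C^N$ be subspaces of dimension $b\ge2$, any $j$ of which span a space of dimension $\min(bj,N)$. If $N\ge k+b-1$, then the ideal of the coordinates of $y_1\wedge\dots\wedge y_k$ on $\pr(B_1)\times\dots\times\pr(B_k)$ has log canonical threshold at least~$b$.
\end{proposition}

Thresholds of similar determinants occur in Berman's theory of Gibbs stability, see~\cite{Fuj}.

Section~\ref{prelim} fixes the language of valuations. Section~\ref{linear} treats points in linear spaces, and Section~\ref{product} treats points on $\pr(A)\times\pr(B)$. Theorem~\ref{thm:main} is proved in Section~\ref{trilinear}.

\section{Log discrepancies of points}\label{prelim}

A \emph{valued field} is a finitely generated extension $K$ of~$\C$ with a valuation~$v$ that is trivial or a positive rational multiple of a divisorial valuation. Subfields containing~$\C$ are again valued fields. We write $R$ for the valuation ring, a bar for reduction to the residue field, and $t^s$ for an element of valuation~$s$. Lengths of $R$-modules are normalized by $\ell(R/t^sR)=s$.

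A lattice in a $K$-vector space assigns a valuation to each vector. It induces lattices in subspaces, quotients, duals and exterior powers. A vector is \emph{primitive} if its valuation is zero. Points of projective spaces are represented by primitive vectors. A \emph{generic element} of a lattice is a combination of a basis with new indeterminates as coefficients, valued by the Gauss extension of~$v$.

We give $\Omega_{K/\C}$ the lattice spanned by the forms $dg/g$. When $v$ is nontrivial, a basis consists of the logarithmic differentials of a uniformizer and of lifts of a transcendence basis of the residue field. It follows that for a subfield $F\subseteq K$ the lattice induced on $K\otimes\Omega_{F/\C}$ is the one coming from~$F$. We give $\Omega_{K/F}$ the quotient lattice. Then
\begin{equation}\label{eq:dg}
v(dg)\ge v(g)\qquad\text{for all }g\in K .
\end{equation}

\begin{definition}
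For $z=(z_1,\dots,z_s)\in R^s$ we set $\lambda(z|F)=v(dz_1\wedge\dots\wedge dz_s)$, computed in $\bigwedge^s\Omega_{K/F}$, and $\lambda(z)=\lambda(z|\C)$. For a $K$-point of a smooth projective variety we use its local coordinates at its reduction.
\end{definition}

If $z$ is a generic point of the variety, then $\lambda(z)$ is the log discrepancy of the restriction of~$v$ to~$\C(z)$. It vanishes only if this restriction is trivial. In general $\lambda(z|F)\ge0$, it does not decrease when $F$ grows, and
\[
\lambda(z,z'|F)=\lambda(z|F)+\lambda(z'|F(z)).
\]
For vectors or blocks of vectors $w_1,\dots,w_r$, the function $h(S)=v(\bigwedge_{i\in S}w_i)$ is supermodular. So its average over the sets of size~$k$ is convex in~$k$, and we have the analogue of Han's inequality:
\begin{equation}\label{eq:han}
\operatorname*{average}_{|S|=k}\,h(S)\le\frac kr\,h(\{1,\dots,r\}).
\end{equation}

Let $\Theta$ be the lattice of $F$-derivations of~$K$ dual to that of $\Omega_{K/F}$. Its elements act on every $K$-vector space defined over~$F$. By~\eqref{eq:dg} they preserve the lattices defined over~$F$, and a derivation preserving a lattice~$M$ preserves every $t^sM$.

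\begin{lemma}\label{lem:orbit}
Let $M'\subseteq M$ be lattices in a space of dimension~$b$ defined over~$F$. Let $\Theta'\subseteq\Theta$ be a submodule preserving~$M'$. Then the elements of~$\Theta'$ that preserve~$M$ form a submodule of colength at most $(b-1)\,\ell(M/M')$.
\end{lemma}

\begin{proof}
Choose a basis $e_i$ of~$M'$ such that the $t^{-s_i}e_i$ are a basis of~$M$. For $\partial\in\Theta'$ write $\partial e_i=\sum u_{ij}e_j$ with $u_{ij}\in R$. Then $\partial$ preserves~$M$ if $v(u_{ij})\ge s_i-s_j$ for all $i,j$. These conditions have total length $\sum_{i<j}|s_i-s_j|\le(b-1)\sum s_i$.
\end{proof}

\section{Points in linear spaces in general position}\label{linear}

We write $x_+=\max(x,0)$. Proposition~\ref{prop:intro} is the case $F=\C$ of the next statement.

\begin{proposition}\label{prop:lgp}
Let $F\subseteq K$ be valued fields. Let $Q$ be a $K$-vector space of dimension~$N$ with a lattice~$\Lambda$, and let $B_1,\dots,B_k$ be subspaces of dimension $b\ge2$, all defined over~$F$. Assume that any $j$ of the reductions $\bar B_i$ span a space of dimension $\min(bj,N)$, and that $N\ge k+b-1$. If $y\in\prod\pr(B_i)$ is generic over~$F$, then
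\[
\lambda(y|F)\ \ge\ b\,v(y_1\wedge\dots\wedge y_k).
\]
\end{proposition}

\begin{proof}
The $y_i$ are linearly independent by Rado's criterion. Put $I=v(y_1\wedge\dots\wedge y_k)$. If $bk\le N$ then $I=0$, so assume $bk>N$. Set
\[
Y=\Lambda+t^{-I}\textstyle\sum_i Ry_i,\qquad \Lambda_i=B_i\cap\Lambda,\qquad M_i=B_i\cap Y,\qquad m_i=\ell(M_i/\Lambda_i).
\]
Then $\ell(Y/\Lambda)=(k-1)I$. Let $\Theta_*\subseteq\Theta$ consist of the derivations that preserve every~$M_i$. Under $\partial\mapsto(\partial y_i)$, the image of~$\Theta$ in $\bigoplus\Lambda_i/Ry_i$ has colength $\lambda(y|F)$. For $\partial\in\Theta_*$ both $y_i$ and $\partial y_i$ lie in $t^IM_i$. Comparing determinants of lattices gives
\begin{equation}\label{eq:first}
\lambda(y|F)+\ell(\Theta/\Theta_*)\ \ge\ \sum_i(bI-m_i).
\end{equation}
We bound $\ell(\Theta/\Theta_*)$ by building the $M_i$ from the relations among them.

\smallskip
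\emph{Step 1: relations.} For $S\subseteq\{1,\dots,k\}$ let
\[
\cA(S)=\ker\Bigl(\bigoplus_{i\in S}B_i/\Lambda_i\to Q/\Lambda\Bigr),\qquad
\cR(S)=\cA(S)\cap\bigoplus_{i\in S}M_i/\Lambda_i .
\]
By hypothesis $\bigoplus_{i\in S}\Lambda_i\to\Lambda$ is split injective or surjective. Hence $\cA(S)$ is its kernel tensored with $K/R$, so $\cA(S)\cong(K/R)^{(b|S|-N)_+}$. It is preserved by~$\Theta$.

Write $\cR_j=\cR(\{1,\dots,j\})$. For $i\le j$ let $M_i(j)/\Lambda_i$ be the projection of~$\cR_j$ to the $i$-th summand, and let $\mu_i(j)$ be its length. Numbering the points from the last one downwards, we can arrange that
\begin{equation}\label{eq:min}
\mu_j(j)\le\mu_i(j)\qquad\text{for all }i\le j .
\end{equation}
Let $j_0=\lfloor N/b\rfloor+1$. Then $\cR_j=0$ for $j<j_0$, and we call $j_0,\dots,k$ the \emph{levels}. Since $\bigoplus M_i/\Lambda_i$ maps onto $Y/\Lambda$, we have
\begin{equation}\label{eq:length}
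\sum_j\mu_j(j)=\ell(\cR_k)=\sum_im_i-(k-1)I .
\end{equation}

\smallskip
\emph{Step 2: equations for the relations.} A basis of the dual of~$M_i$ gives $b$ homomorphisms $B_i/\Lambda_i\to K/R$ with common kernel $M_i/\Lambda_i$. We call them the \emph{conditions at~$i$}. Let $S_j=\{2,\dots,j\}$. As $M_j=B_j\cap Y$, the conditions at $2,\dots,j-1$ already cut out $\cR(S_j)$ in $\cA(S_j)$. They therefore generate the annihilator of $\cR(S_j)$, which is a free module of rank $(b(j-1)-N)_+$. It surjects onto the corresponding module for~$S_{j-1}$. By Nakayama's lemma these modules have nested bases $\cB_{j_0}\subseteq\dots\subseteq\cB_k$, where $\cB_j$ consists of conditions at $2,\dots,j-1$.

For a level~$j$ and $2\le i\le j$, let $c_i(j)$ be the minimum of $b-1$ and the number of conditions at~$i$ in~$\cB_j$. Let $c_1(j)=\min(b,bj-N)-1$. Each $c_i$ is nondecreasing, $c_j(j)=0$, and
\begin{equation}\label{eq:closed}
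\sum_{i\le j}c_i(j)\le bj-N-1 .
\end{equation}

\smallskip
\emph{Step 3: derivations.} Let $\Theta_j\subseteq\Theta$ consist of the derivations that preserve $\cR_1,\dots,\cR_j$. Thus $\Theta_{j_0-1}=\Theta$. We claim that
\begin{equation}\label{eq:step}
\ell(\Theta_{j-1}/\Theta_j)\le\sum_{i<j}c_i(j)\bigl(\mu_i(j)-\mu_i(j-1)\bigr).
\end{equation}
Require of $\partial\in\Theta_{j-1}$ that it preserve $M_1(j)$, and also $M_i(j)$ whenever all $b$ conditions at~$i$ are in~$\cB_j$. By Lemma~\ref{lem:orbit} this costs at most the corresponding terms of~\eqref{eq:step}. When $bj-N<b$, we apply the lemma for $i=1$ inside $B_1\cap(B_2+\dots+B_j)$, which has dimension $bj-N$. For any other condition $\chi\in\cB_j$, at a point~$i$, require that $\chi\circ\partial$ vanish on $M_i(j)$. This is a homomorphism $M_i(j)/M_i(j-1)\to K/R$, so the cost is at most $\mu_i(j)-\mu_i(j-1)$.

Suppose that $\partial$ meets these requirements and that $u\in\cR_j$. Choose $u'\in\cR_j$ with the same first component as~$\partial u$. Then $\partial u-u'$ lies in $\cA(S_j)$ and satisfies~$\cB_j$, so it lies in $\cR(S_j)$. Hence $\partial\in\Theta_j$, which proves~\eqref{eq:step}.

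By Lemma~\ref{lem:orbit}, passing from $\Theta_k$ to $\Theta_k\cap\Theta_*$ costs at most $(b-1)\sum(m_i-\mu_i(k))$. To add up these costs, attach to each point~$i$ the $b-1$ \emph{tokens} $(i,1),\dots,(i,b-1)$. Say that $(i,s)$ is \emph{open} at a level $j\ge i$ if $c_i(j)<s$. These levels form an interval, which starts at $\max(i,j_0)$ if it is not empty. The \emph{value} of the token is $\mu_i(j)$ for the last such level, and zero if there is none. Telescoping, we get
\begin{equation}\label{eq:tokens}
\ell(\Theta/\Theta_*)\le(b-1)\sum_im_i-(\text{sum of the values of all tokens}).
\end{equation}

\smallskip
\emph{Step 4: a matching.} We assign to each level $b$ tokens that are open there, using no token twice. By~\eqref{eq:closed}, the number of tokens open at some level in $[j_1,j_2]$ is at least
\[
(b-1)j_2-(bj_1-N-1)\ \ge\ b\,(j_2-j_1+1),
\]
because $N\ge j_2+b-1$. Now take any set of levels with extremes $j_1$ and~$j_2$. A token counted above that is open at none of them belongs to a point~$i$ lying in a gap of the set. So each omitted level removes at most $b-1$ tokens. Hall's marriage theorem gives the assignment.

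By~\eqref{eq:min}, a token open at level~$j$ has value at least $\mu_j(j)$. So \eqref{eq:length} and~\eqref{eq:tokens} give $\ell(\Theta/\Theta_*)\le b(k-1)I-\sum m_i$. With~\eqref{eq:first} this yields $\lambda(y|F)\ge bI$.
\end{proof}

\section{Points on $\pr(A)\times\pr(B)$}\label{product}

The spaces $x_i\otimes B\subseteq A\otimes B$ are in general position only as long as the reductions of the~$x_i$ are. In this section we measure what is lost otherwise.

Let $x=(x_1,\dots,x_k)$ be a generic point of $\pr(A)^k$, and let $v$ be a valuation on $F=\C(x)$. Fix multiplicities $\beta=(\beta_1,\dots,\beta_k)$ with $0\le\beta_i\le b$ and sum $|\beta|\le ab$. In a valued extension of~$F$, consider subspaces $P_i\subseteq B\otimes K$ of dimensions~$\beta_i$, with $P=(P_1,\dots,P_k)$ generic over~$F$. The spaces $x_i\otimes P_i$ are independent. To see this, specialize the $P_i$ to coordinate subspaces that use each basis vector at most $a$ times. Let $I(P)$ be the valuation of the exterior product of bases of the lattices of the $x_i\otimes P_i$, and set
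\[
\varphi(P)=I(P)-\tfrac1b\,\lambda(P|F),\qquad \Phi_\beta(v)=\sup_P\varphi(P).
\]
The supremum is over all extensions and all such~$P$. It is nonnegative, and it does not increase if some $\beta_i$ is replaced by zero.

\begin{lemma}\label{lem:one}
Fix~$i$ and the $P_j$ for $j\ne i$, with $\sum_{j\ne i}\beta_j\le b(a-1)$. Let $P^0$ and $P^b$ be the tuples with $P_i=0$ and $P_i=B$, and let $D=I(P^b)-I(P^0)$. Then
\[
\varphi(P)\le\varphi(P^0)+\beta_iD/b ,
\]
and for each~$\beta_i$ equality holds for a suitable~$P_i$. In particular $\Phi_\beta$ is convex in~$\beta_i$.
\end{lemma}

\begin{proof}
The injection of $x_i\otimes B$ into the quotient by the other spaces induces a new lattice on $B\otimes K$. It contains the standard one with colength~$D$. Let $\lambda'\ge0$ be $\lambda(P_i|F(P^0))$ computed for the new lattice. The canonical bundle of the Grassmannian has fibre $(\det P_i)^{b}\otimes(\det B)^{-\beta_i}$. Hence
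\[
\lambda(P_i|F(P^0))=\lambda'+b\bigl(I(P)-I(P^0)\bigr)-\beta_iD .
\]
Finally $\lambda'=0$ if $P_i$ is spanned by generic elements of the new lattice.
\end{proof}

We call $v$ \emph{symmetric} if it is invariant under permutations of the~$x_i$. In this case the exterior product of any $l\le\min(k,a)$ of the~$x_i$ has valuation $\delta_1+\dots+\delta_l$, where $0=\delta_1\le\delta_2\le\cdots$. Put $\rho_l=\delta_{l+1}-\delta_l$. Sums over~$l$ range over $1\le l<\min(k,a)$.

\begin{lemma}\label{lem:tails}
Let $v$ be symmetric or trivial.
\begin{enumerate}[label=(\roman*)]
\item $\lambda(x)\ge\sum_l\rho_l\,(k-l)(a-l)$.
\item Suppose that $|\beta|\le b(a-1)+1$ and that, after omitting zeros, $\beta$ has one of the forms $(1,\dots,1)$, $(b,1,\dots,1)$, $(b,h,1,\dots,1)$. Then
\[
\Phi_\beta(v)\le\sum_l\rho_l\,t_l(\beta),\qquad
t_l(\beta)=\min\Bigl\{\sum_{i>l}\beta_i,\ \bigl(|\beta|-1-b(l-1)\bigr)_+\Bigr\}.
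\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a basis $e_j$ of the lattice of $A\otimes F$, defined over $\C(x_1,\dots,x_{i-1})$ and adapted to the flag spanned by these points. By symmetry the $j$-th coordinate of~$x_i$ has valuation at least $\delta_{\min(i,j)}$. So \eqref{eq:dg} gives $\lambda(x_i|\C(x_1,\dots,x_{i-1}))\ge\sum_{l<i}\rho_l(a-l)$. Now sum over~$i$.

(ii) Omit the points with $\beta_i=0$, and replace $A\otimes F$ by the span of the others. In a basis adapted to the flag of $x_1,x_2,\dots$ we have $x_i=\sum_jt^{\delta_j}\xi_{ij}e_j$ with integral~$\xi_{ij}$. Any $l$ rows of~$\bar\xi$ have a nonzero minor on a set of columns of least total weight $\delta_1+\dots+\delta_l$.

Keep $\xi$ and~$P$ fixed, and regard $I(P)$ as a function of the weights. The first $l$ points involve only $e_1,\dots,e_l$. So lowering $\rho_l$ to zero lowers $I(P)$ by at most $\rho_l\sum_{i>l}\beta_i$, and it preserves the property of the minors. Do this for every~$l$ for which the first term defining $t_l$ is minimal. If no $\beta_i$ equals~$1$, then $I(P)$ has become zero and we are done.

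Otherwise our matrix has at least $|\beta|+b-1$ columns. Make a general change of basis among the $e_j$ of equal weight. Then for every~$l$, all $l\times l$ minors of the first $l$ columns of~$\bar\xi$ are nonzero. Retain the first $|\beta|+b-1$ columns in the order $e_1\otimes B,\ e_2\otimes B,\dots$, using a general basis of~$B$. Their weights add up to $\sum_l\rho_l(|\beta|+b-1-bl)_+$. So $I(P)$ is at most this sum plus~$I'$, where $I'$ is computed on the retained columns with all weights removed.

On these columns, the reductions of any collection of the spaces $\xi_i\otimes B$ are independent or span everything. This stays true if $\xi_2\otimes B$ is replaced by $\xi_2\otimes P_2$, since the basis of~$B$ is general. Divide by the spaces $\xi_i\otimes P_i$ with $\beta_i>1$. The points of multiplicity one then satisfy the hypotheses of Proposition~\ref{prop:lgp}, over $F(P_2)$ if $\beta_2>1$ and over~$F$ otherwise. Hence $bI'\le\lambda(P|F)$.
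\end{proof}

To pass from symmetric to arbitrary valuations, we use the canonical bundle formula of Kawamata and Ambro~\cite{Amb}, in the form of \cite[Theorem~3.6]{FG}. Let $Y\to Z$ be a fibration of normal projective varieties and $\Delta\ge0$ a $\Q$-divisor. Assume that $K_Y+\Delta$ is $\Q$-linearly equivalent to a pullback, and that $(Y,\Delta)$ is log canonical over the generic point of~$Z$. Then the moduli part is nef on some birational model of~$Z$, and it is given by pullback on all higher models.

\begin{lemma}\label{lem:positive}
Suppose that $|\beta|\le b(a-1)+1$, and that all $\beta_i$ equal~$1$ except possibly one, which is $0$ or~$b$. For every valuation~$v_0$ and every $\varepsilon>0$ there is an effective $\Q$-divisor $E$ on $\pr(A)^k$, of degree at most $\beta_i+\varepsilon$ in~$x_i$, such that
\[
v(E)\ge\Phi_\beta(v)\ \text{ for all }v,\qquad v_0(E)\le\Phi_\beta(v_0)+\varepsilon .
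\]
\end{lemma}

\begin{proof}
Let $Z=\pr(A)^k$ and $Y=Z\times\prod_{\beta_i=1}\pr(B)$. Let $\Delta$ be $b$ times the average of many general members of the linear system of maximal minors that defines~$I(P)$. Then $K_Y+\Delta$ is the pullback of $K_Z+b\,\cO(\beta)$. The generic fibre is log canonical by Lemma~\ref{lem:tails} for the trivial valuation.

Define $\Phi^\Delta$ like~$\Phi_\beta$, with $v(\Delta)/b$ in place of~$I(P)$. Then $\Phi^\Delta\ge\Phi_\beta$. Equality holds at~$v_0$ if $\Delta$ is general, by Bertini's theorem on a log resolution. For a prime divisor~$G$ over~$Z$, the log canonical threshold over the generic point of~$G$ is its log discrepancy minus $b\,\Phi^\Delta(\operatorname{ord}_G)$. So on a model $\mu\colon Z'\to Z$ the moduli part is $b$ times
\[
L=\mu^*\cO(\beta)-E_0,\qquad E_0=\sum_G\Phi^\Delta(\operatorname{ord}_G)\,G .
\]
On a suitable model, $L$ is nef and $\Phi^\Delta(v)=v(E_0)$ for all~$v$. Choose an effective exceptional $\Q$-divisor $E_1$ such that $H=\mu^*\cO(1,\dots,1)-E_1$ is ample. For small rational $\varepsilon'>0$, choose an effective $E_2\sim_\Q L+\varepsilon'H$ that does not contain the centre of~$v_0$. Then $E_0+\varepsilon'E_1+E_2$ is the pullback of the required divisor.
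\end{proof}

\begin{lemma}\label{lem:symmetric}
Let $\Phi$ be a positive rational combination of functions as in Lemma~\ref{lem:positive}, invariant under permutations of the points, and let $a'>0$. If $\lambda(x)\ge a'\Phi(v)$ for all symmetric~$v$, then the same holds for all~$v$.
\end{lemma}

\begin{proof}
Let $\mathfrak a_m$ be the ideal generated by the multihomogeneous forms~$g$ with $v(g)\ge m\Phi(v)$ for all~$v$. This is a graded sequence, and $v(\mathfrak a_m)/m\to\Phi(v)$ along divisible~$m$, by Lemma~\ref{lem:positive}. Its asymptotic multiplier ideals $\mathfrak b_m$ are invariant under $\GL(A)\times\mathfrak S_k$ and satisfy
\[
m\Phi(v)-\lambda(x)\le v(\mathfrak b_m)\le m\Phi(v),
\]
see \cite[Section~2]{JM}. We claim that the log canonical threshold of~$\mathfrak b_m$, if finite, is computed by a symmetric valuation. It is then at least $a'/m$. So $\lambda(x)\ge a'(\Phi(v)-\lambda(x)/m)$ for all~$v$, and we let $m\to\infty$.

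The locus where the threshold is attained is closed and $\GL(A)$-stable. So it contains a point~$o$ of the small diagonal, which is fixed by~$\mathfrak S_k$. Take an $\mathfrak S_k$-equivariant log resolution on which distinct translates of each component of the normal crossing divisor are disjoint. Perturb $\mathfrak b_m$ by a small power of an invariant ideal whose pullback is supported on these components, with general invariant coefficients. Among the components meeting the fibre over~$o$, exactly one orbit computes the perturbed threshold, and it computes the original one as well. Its union is connected near that fibre by the connectedness theorem \cite[Theorem~5.48]{KM}. Hence the orbit is a single divisor.
\end{proof}

From now on $4\le a\le b$. Define
\[
k(a,b)=\begin{cases}
2b-2&\text{if }a=4,\\
2b+2&\text{if }a=5,\ b\le10,\\
\lfloor5(b-1)/2\rfloor&\text{if }a=5,\ b\ge11,\\
\lceil ab/2\rceil-3&\text{if }a\ge6 .
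\end{cases}
\]
Call $(a,b)$ \emph{long} if $a=4$, $b\ge9$ or $a=5$, $b\ge11$, and \emph{short} otherwise. Put $q=1-1/b$ and $\pi=1-(1-1/a)q$. Let $\Phi_{i,h}$ be $\Phi_\beta$ for $\beta_i=h$ and all other multiplicities~$1$. Set
\[
\Phi^\sharp=\Phi_{(1,\dots,1)}\quad\text{(long case)},\qquad
\Phi^\sharp=\frac1k\sum_i\bigl((1-\pi)\Phi_{i,0}+\pi\Phi_{i,b}\bigr)\quad\text{(short case)}.
\]

\begin{lemma}\label{lem:numerics}
If $2\le k\le k(a,b)$ and $v$ is nontrivial on~$F$, then $\lambda(x)>a\,\Phi^\sharp(v)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:one}, $\Phi_\beta$ does not decrease on average if a multiplicity~$1$ is raised to~$h$ with probability $1/h$ and set to zero otherwise. We use such moves to bound $\Phi^\sharp$ by $\EE\,\Phi_\beta$ for a random~$\beta$ as in Lemma~\ref{lem:tails}(ii). We then find numbers $\tau_l\ge\EE\,t_l(\beta)$ with
\begin{equation}\label{eq:tau}
\tau_l<(k-l)(1-l/a)\qquad\text{for }1\le l<\min(k,a).
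\end{equation}
Lemmas~\ref{lem:tails} and~\ref{lem:symmetric} then give $\lambda(x)\ge a'\Phi^\sharp(v)$ for some $a'>a$.

\smallskip
\emph{The long case.} Adding generic points, we may assume $k=k(a,b)$. Apply the move with $h=b$ to the first $k-b-1$ points in turn, stopping as soon as one is raised. This happens with probability $1-q^{k-b-1}>1/2$. We have $b+1\le|\beta|\le k+b-1\le b(a-1)$ and $\EE|\beta|=k$. So we can take
\[
\tau_1=k-1-\frac{b-1}2,\qquad\tau_2=k-b-1,\qquad\tau_3=\frac{a-3}{a-2}\,\tau_2,
\]
and $\tau_4=k-2b-2$ if $a=5$. Here $\tau_3$ comes from convexity, since $0\le|\beta|-b-1\le b(a-2)$. Substituting the value of~$k$ gives~\eqref{eq:tau}.

\smallskip
\emph{The short case.} For symmetric~$v$ all terms of~$\Phi^\sharp$ agree. Thus the first point is raised to~$b$ with probability~$\pi$, and otherwise removed. In the latter event we apply the move with $h=b$ to the following points until one is raised. Let $G_1$ be the index of the point raised to~$b$. We then continue until a second point, of index~$G_2$, is raised. For this stage we use $h=4$ if $a=4$, and $h=b$ if $a\ge5$. Throughout, $|\beta|\le b+h+k-2\le b(a-1)$.

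Define $G_1,G_2$ by an infinite sequence of trials, so that their law does not depend on~$k$. We can take
\[
\tau_1=\EE(k-G_1)_+,\qquad\tau_2=\EE(k-G_2)_+,
\]
\[
\tau_l=\EE\bigl(k-G_2+h-1-(l-2)b\bigr)_+\qquad(l\ge3).
\]
Each $\tau_l$ is convex in~$k$ and vanishes at $k=l$. It therefore suffices to check~\eqref{eq:tau} for $k=k(a,b)$. For $a=4$ the table gives $\tau_l$, rounded up, and the right hand side of~\eqref{eq:tau}.
\[
\begin{array}{c|ccccc}
 &b=4&b=5&b=6&b=7&b=8\\ \hline
l=1&3.29<3.75&4.63<5.25&5.98<6.75&7.33<8.25&8.68<9.75\\
l=2&1.13<2&2.08<3&3.17<4&4.35<5&5.58<6\\
l=3&0.68<0.75&1.02<1.25&1.40<1.75&1.81<2.25&2.24<2.75
\end{array}
\]

Let $a\ge5$. Put $z=k-2$, $u=z/b\ge2$, $w_0=q^z\le e^{-u}$ and $w_1=uq^{z-1}\le ue^{-u}$. We have $\tau_1=k-1-(1-\pi)b(1-q^{k-1})<k-1-b/2$. Since $k<ab/2$, this gives \eqref{eq:tau} for $l=1$. Next $\tau_3=z-H$, where
\[
H=b(1-w_0)+(1-1/a)(b-1)(1-w_0-w_1).
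\]
So for $l=3$ we need $H>1+3(z-1)/a$.

If $a=5$, then $u=2$ and the right hand side is $1.2\,b+0.4$. We have $H>6.46$ for $b=5$, $H>7.8$ for $b=6$, and $H\ge1.339\,b-0.476$ in general. These bounds suffice.

If $a\ge6$, the right hand side is at most $1.5\,b+1-16.5/a$. Put $u'=(3-u)_+$. By concavity, $1-w_0\ge0.95-0.09u'$ and $1-w_0-w_1\ge0.8-0.21u'$. Hence $H\ge1.616\,b-0.667-0.265\,bu'$. This suffices because $b\ge a$, while $bu'\le5$ for $a=6,7$ and $u'=0$ for $a\ge8$.

The case $l=2$ follows from $\tau_2\le\tau_3+1$. For $l\ge4$ convexity gives
\[
\tau_l\le\tau_3\Bigl(1-\frac{(l-3)b}{k-3}\Bigr)_+ .
\]
As $(a-3)(b-1)\ge k-4$, we have $(a-3)\bigl(k-3-(l-3)b\bigr)\le(k-l)(a-l)$. This completes the proof of~\eqref{eq:tau}.
\end{proof}

Let $b'=b-a$ in the long case and $b'=b$ in the short case. Then $k(a,b)\le b'(a-1)+1$. We define $\Psi(x)$ as $(b-a)\,\Phi_{(1,\dots,1)}(v)$, computed with a space of dimension~$b'$ in place of~$B$. Lemma~\ref{lem:positive} applies to this function. We can now prove the local estimate.

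\begin{theorem}\label{thm:local}
Let $k\le k(a,b)$, and let $p=(x_i\otimes y_i)_{i\le k}$ be a generic point of $(\pr(A)\times\pr(B))^k$ over a valued field. Put $I=v(p_1\wedge\dots\wedge p_k)$. Then
\[
\lambda(p)-bI+\Psi(x)\ge0 .
\]
If $v$ is nontrivial and integer valued on $\C(p)$, then the left hand side is at least~$1$.
\end{theorem}

\begin{proof}
The first statement follows from the second by rescaling~$v$. The second is clear if $I=0$. Omitting a point does not increase $\lambda(p)$ or $\Psi(x)$. So we may assume that omitting any point lowers~$I$. Then $D\ge1$ in Lemma~\ref{lem:one}, for every~$i$.

Let $\varphi=I-\lambda(y|F)/b\in\frac1b\Z$, so that $\lambda(p)-bI=\lambda(x)-b\varphi$. By Lemma~\ref{lem:one},
\begin{equation}\label{eq:gain}
(1-\pi)\Phi_{i,0}+\pi\Phi_{i,b}\ \ge\ \varphi+\Bigl(\pi-\frac1b\Bigr)D\ \ge\ \varphi+\frac{b-1}{ab}.
\end{equation}
If $v$ is trivial on~$F$, the left hand side vanishes by Lemma~\ref{lem:tails}. Then $-b\varphi\ge1$ and we are done. So assume that $v$ is nontrivial on~$F$.

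In the short case, Lemma~\ref{lem:numerics} and~\eqref{eq:gain} give $\lambda(x)-a\varphi>1-1/b$. Hence $\lambda(x)-a\varphi\ge1$. As $\Psi(x)\ge(b-a)\varphi$, the theorem follows.

In the long case, choose coordinates on~$B$ so that the first coordinate of each~$y_i$ can be taken to be~$1$. By~\eqref{eq:han} we can keep $b'-1$ of the other coordinates so that the projected points satisfy $\lambda(y'|F)\le\frac{b'}b\lambda(y|F)$. The valuation $I'$ of $\bigwedge x_i\otimes y'_i$ is at least~$I$. So the integer $m=b'I'-\lambda(y'|F)$ satisfies $b'\varphi\le m\le\Psi(x)$. The integer $\lambda(x)-b\varphi+m$ is at least $\lambda(x)-a\varphi$, which is positive by Lemma~\ref{lem:numerics}.
\end{proof}

\section{Tensors of format $(a,b,c)$}\label{trilinear}

Assume that $4\le a\le b\le c$ and that the format is identifiable. Put
\[
n=a+b-2,\qquad \nu=a-2,\qquad e=ab-r,\qquad k=\Bigl\lceil\frac{rn}{c+\nu}\Bigr\rceil,\qquad s=\frac kr .
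\]
Then \eqref{eq:perfect} reads $rn=ce$, so $e>0$. Also $k\le r$.

\begin{lemma}\label{lem:k}
We have $k\le k(a,b)$.
\end{lemma}

\begin{proof}
The integer $k$ is the ceiling of
\[
k_0=\frac{ab}{1+(c+\nu)/n+\nu/c}.
\]
The denominator is at least $2+\nu/n$. For $a\ge6$ this gives $k_0\le ab/2-ab\nu/(4b+6\nu)\le ab/2-3$.

The denominator increases with~$c$ when $c^2\ge\nu n$. For $a=5$ we get $k_0\le5b^2/(2b+3)$. This is at most $2b+2$ for $b\le10$, and less than $5b/2-3$ for $b\ge11$. For $a=4$, equation~\eqref{eq:perfect} has no integral solution~$r$ with $c=b$ or $c=b+1$. So $c\ge b+2$ and $k_0\le2b(b+2)/(b+4)\le2b-2$.
\end{proof}

Let $K_0$ be the function field of $\pr=\pr(A\otimes B\otimes C)$. Write its generic point as $T=\sum_{i=1}^rp_i\otimes z_i$ with $p_i=x_i\otimes y_i$. By uniqueness, the summands generate a Galois extension $K$ of~$K_0$ with group~$\mathfrak S_r$. The tuple $(p_i,z_i)_{i\le r}$ is generic.

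We consider the valuations~$v$ of~$K$ that extend $\operatorname{ord}_\Delta$ for a prime divisor $\Delta\subseteq\pr$. For a function~$h$ of~$v$, let $\langle h\rangle$ be the sum over~$\Delta$ of $\deg\Delta$ times the average of~$h$ above~$\Delta$. If $h$ is the order of a rational section of a line bundle on the normalization of~$\pr$ in~$K$, then $\langle h\rangle$ depends only on the bundle. We call it the degree, and we ignore subsets of codimension two. For a $K$-point of a projective space, $\hgt$ denotes the degree of the pullback of~$\cO(1)$. Put
\[
\gamma_1=\sum_i\hgt(x_i),\qquad\gamma_2=\sum_i\hgt(y_i),\qquad\gamma=\gamma_1+\gamma_2,
\]
and $\kappa=\hgt(p_1\wedge\dots\wedge p_r)\ge0$.

Let $W$ be the $e$-dimensional space of bilinear forms that vanish at all the~$p_i$. It defines a subbundle of a trivial bundle, of degree~$-\kappa$. Let $\Omega_i$ be the cotangent space of $\pr(A)\times\pr(B)$ at~$p_i$, with its natural lattice. To each~$v$ we attach the following numbers.
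\begin{itemize}
\item $I(S)=v(\bigwedge_{i\in S}p_i)$ for $S\subseteq\{1,\dots,r\}$, and $I=I(\{1,\dots,r\})$.
\item $o_i$ is the colength of the image of the lattice of~$W$ in~$\Omega_i$ under $g\mapsto g(dp_i)$.
\item $\Psi$ is the average of $\Psi((x_i)_{i\in S})$ over the sets~$S$ of size~$k$.
\item $\alpha$ is defined like $\lambda(p)$, but with the lattice generated by the forms that are regular at the generic point of~$\Delta$.
\end{itemize}
The last lattice has colength one in the logarithmic lattice. Hence $\alpha\ge\lambda(p)-1$. Moreover $\alpha\ge0$ if $v$ is unramified over~$K_0$.

\begin{lemma}\label{lem:global}
The maps $W\to\Omega_i$ are surjective, and
\begin{align*}
\langle\alpha\rangle&=a\gamma_1+b\gamma_2-c(\kappa+e),&
\langle I\rangle&=\gamma-\kappa,\\
\Bigl\langle\sum_io_i\Bigr\rangle&\le c\kappa+n\gamma-a\gamma_1-b\gamma_2,&
\langle\Psi\rangle&\le s(b-a)\gamma_1 .
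\end{align*}
\end{lemma}

\begin{proof}
By apolarity, $W\otimes C^*$ lies in the hyperplane $T^\perp$, which is the fibre of $\Omega_\pr(1)$. For $g\in W$ and $\zeta\in C^*$ we have
\begin{equation}\label{eq:dT}
(g\otimes\zeta)(dT)=\sum_i\zeta(z_i)\,g(dp_i).
\end{equation}
So $W\otimes C^*\to\bigoplus\Omega_i$ is injective. It is bijective since $ce=rn$, and this gives the first claim. It also shows that the differentials of the~$p_i$ span the subbundle $W\otimes C^*(-1)$ of~$\Omega_\pr$, which has degree $-c(\kappa+e)$. The pullback of the canonical bundle of $(\pr(A)\times\pr(B))^r$ has degree $-a\gamma_1-b\gamma_2$. The difference of these degrees is~$\langle\alpha\rangle$.

Now replace the $z_i$ in~\eqref{eq:dT} by general constant vectors. We obtain a generically bijective map of bundles $W\otimes C^*\to\bigoplus p_i^*\Omega(1,1)$. Its determinant has degree $c\kappa+n\gamma-a\gamma_1-b\gamma_2$ and valuation at least $\sum o_i$.

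The formula for $\langle I\rangle$ is immediate. The bound for $\langle\Psi\rangle$ follows by pulling back the divisors of Lemma~\ref{lem:positive} and letting $\varepsilon\to0$.
\end{proof}

We normalize each $x_i$ and~$y_i$ by setting a unit coordinate equal to~$1$. Put $d_j=I(\{1,\dots,j\})-I(\{1,\dots,j-1\})$.

\begin{lemma}\label{lem:first}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $g$ be an integral bilinear form vanishing at $p_1,\dots,p_{j-1}$. Then $g(dp_j)$ has valuation at least~$d_j$, as a differential relative to any field containing $\C(p_1,\dots,p_{j-1})$.
\item If $\bar p_i=\bar p_j$ with $i\ne j$, then $o_j>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The lattice of such forms has a basis over $\C(p_1,\dots,p_{j-1})$. For $g$ in this basis $g(dp_j)=d(g(p_j))$ and $v(g(p_j))\ge d_j$, so \eqref{eq:dg} applies.

(ii) The primitive multiple of $p_i-p_j$ reduces to a nonzero tangent vector at~$\bar p_j$, and $\bar W$ annihilates it.
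\end{proof}

\begin{proposition}\label{prop:pointwise}
For every~$v$ we have
\begin{equation}\label{eq:pointwise}
\alpha\ \ge\ \bigl(sb+(1-s)n\bigr)I-(1-s)\sum_io_i-\Psi .
\end{equation}
\end{proposition}

\begin{proof}
If $\lambda(p)=0$, then $I=0$ and the $\bar p_i$ are distinct. So $v$ is unramified and $\alpha\ge0$. In all other cases we show that $\lambda(p)$ exceeds the right hand side of~\eqref{eq:pointwise} by at least~$1$.

\smallskip
\emph{Unramified valuations.} Here $v$ is integer valued. Fix an order of the points and let $S=\{1,\dots,k\}$. Put $\lambda_j=\lambda(p_j|\C(p_1,\dots,p_{j-1}))$. Lemma~\ref{lem:first}(i), applied to $n$ forms in~$W$, gives $\lambda_j\ge nd_j-o_j$. We claim that
\begin{equation}\label{eq:order}
\lambda(p)\ge1+bI(S)-\Psi(x_S)+n\bigl(I-I(S)\bigr)-\sum_{j>k}o_j .
\end{equation}
If $\lambda(p_S)>0$, this follows from Theorem~\ref{thm:local}.

Otherwise $I(S)=0$. Let $j>k$ be the first index with $\lambda_j>0$. It suffices to show that $\lambda_j\ge nd_j-o_j+1$, which is clear if $d_j=0$. The reductions $\bar p_1,\dots,\bar p_{j-1}$ are general points. There are fewer than $ab-n$ of them, because $e\ge n$. By the general position lemma, their span meets the Segre variety only in these reduced points. So if $d_j>0$, then $\bar p_j$ is one of them. Lemma~\ref{lem:first} now gives $\lambda_j\ge nd_j$ and $o_j\ge1$. This proves~\eqref{eq:order}.

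We average \eqref{eq:order} over all orders. The average of $I(S)$ is at most~$sI$ by~\eqref{eq:han}, and $n\ge b$. The result follows.

\smallskip
\emph{Ramified valuations.} Let $\sigma\ne1$ generate the inertia group. We choose it so that it multiplies the leading term of an element of valuation~$u$ by $\exp(2\pi\sqrt{-1}\,u)$. The points in a cycle of~$\sigma$ have the same reduction, and we normalize them in the same chart. The extra unit will come from the age of~$\sigma$, as in the Reid--Tai criterion~\cite{Tai}.

Adjoin to~$K$ generic elements $f_1,\dots,f_b$ of the lattice of~$W$, using a basis defined over~$K_0$. Extend $\sigma$ by fixing them. Let $F_0=\C(f)$ be the field of their coefficients. Let $m_i$ be the valuation of $f_1(dp_i)\wedge\dots\wedge f_b(dp_i)$ in $\bigwedge^b\Omega_i$. It is the sum of the valuations of the $b$ smallest elementary divisors of $W\to\Omega_i$. So $o'_i=o_i-m_i$ is the sum for the $\nu$ largest. Let $\theta_i$ generate the top exterior power of the lattice of $\Omega_i/\langle f_1(dp_i),\dots,f_b(dp_i)\rangle$. Regard it as a $\nu$-form relative to~$F_0$, and put
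\[
\eta(S)=v\Bigl(\bigwedge_{i\in S}\theta_i\Bigr),\qquad\eta_i=\eta(\{i\}),\qquad\eta=\eta(\{1,\dots,r\}).
\]

Consider the residue form on the variety of pairs $(f,p_S)$ defined by the equations $f_l(p_i)=0$, $i\in S$. We can compute its valuation by eliminating either $b$ coordinates of each~$p_i$, or $|S|$ coefficients of each~$f_l$. For the latter we use a minor of~$p_S$ of valuation~$I(S)$. If $u$ denotes the remaining coefficients, we get
\begin{equation}\label{eq:residue}
\lambda(f)+\eta(S)-\sum_{i\in S}m_i=\lambda(p_S)-bI(S)+\lambda(u|\C(p_S)).
\end{equation}
For $S=\{1,\dots,r\}$ the last term is zero by the choice of~$f$. In particular all terms are finite. Thus $f$ is generic over~$\C$. The $p_i$ are independent generic points, over~$F_0$, of the smooth irreducible $\nu$-fold $\{f=0\}$.

We prove three inequalities.

\smallskip
(a) $\lambda(f)+s\sum_i(\eta_i-m_i)\ge-\Psi$.

Let $|S|=k$, and extend $v$ to $\overline{F_0}(p_S)$, where $\overline{F_0}$ is an algebraic closure. A tensor product of valuations over an algebraically closed field is a valuation, see \cite[Section~3]{Poi}. So the restrictions of~$v$ to the fields $\overline{F_0}(p_i)$ define a product valuation $v^+$ on $F_0(p_S)$. It agrees with~$v$ on each $F_0(p_i)$. It is monomial in the union of transcendence bases in which the factors are monomial. Hence it is of the kind considered in Section~\ref{prelim}, and its value of $\eta(S)$ is $\sum_{i\in S}\eta_i$.

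By construction $v^+\le v$ on polynomials in the coordinates of the~$x_i$. Lemma~\ref{lem:positive}, with $v_0=v$, shows that $\Psi(x_S)$ is no larger for~$v^+$ than for~$v$. Apply \eqref{eq:residue} and Theorem~\ref{thm:local} to~$v^+$. This gives $\lambda(f)+\sum_{i\in S}(\eta_i-m_i)\ge-\Psi(x_S)$. Now average over~$S$.

\smallskip
(b) $\eta-\sum_i\eta_i\ge1$.

By supermodularity it suffices to consider the points in one cycle of~$\sigma$, of length $d\ge2$. Let $p_i$ be one of them. Take a basis $\omega_1,\dots,\omega_\nu$ of the lattice of $\Omega_{F_0(p_i)/F_0}$. The quantity to be bounded is the valuation of the product of all $\sigma^j\omega_l$ with $0\le j<d$. A finite Fourier transform replaces these forms by integral eigenvectors of~$\sigma$, with each $d$-th root of unity occurring $\nu$ times as an eigenvalue. The lattice of differentials has a basis fixed by~$\sigma$. So an integral eigenvector for $\exp(2\pi\sqrt{-1}\,j/d)$ has valuation at least~$j/d$. The total is at least $\nu(d-1)/2\ge1$, because $a\ge4$.

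\smallskip
(c) $\eta+\sum_io'_i-\nu I\ge1$.

Number the points so that $\sigma$ moves~$p_1$. There are $\nu$ integral forms in~$W$ whose differentials at~$p_j$ have product $t^{o'_j}\theta_j$. So Lemma~\ref{lem:first}(i) gives
\[
\eta(\{1,\dots,j\})-\eta(\{1,\dots,j-1\})+o'_j-\nu d_j\ge0 .
\]
For $j=1$ this is strict, since $d_1=0$ and $o'_1>0$ by Lemma~\ref{lem:first}(ii). Hence the left hand side of~(c) is positive.

It is also an integer. Along a cycle of length~$d$, the numbers $o'_i$ are equal and lie in $\frac1d\Z$. We may choose the $\theta_i$ so that $\sigma$ permutes them. Then $\sigma$ multiplies $\bigwedge\theta_i$ by $\operatorname{sgn}(\sigma)^\nu$ and $\bigwedge p_i$ by $\operatorname{sgn}(\sigma)$. Therefore $\eta-\nu I\in\Z$.

\smallskip
By~\eqref{eq:residue} we have $\lambda(p)-bI=\lambda(f)+\eta-\sum m_i$. Using (a), and then (b) and~(c), we obtain
\begin{multline*}
\lambda(p)-bI+\Psi+(1-s)\Bigl(\sum o_i-\nu I\Bigr)\\
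\ge s\Bigl(\eta-\sum\eta_i\Bigr)+(1-s)\Bigl(\eta+\sum o'_i-\nu I\Bigr)\ge1 .
\end{multline*}
Since $b+(1-s)\nu=sb+(1-s)n$, this is the required inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply $\langle\,\cdot\,\rangle$ to~\eqref{eq:pointwise} and substitute Lemma~\ref{lem:global}. The terms in $\gamma_1$ and~$\gamma_2$ cancel, leaving
\[
0\ \le\ \bigl(n-s(c+\nu)\bigr)\kappa-ce .
\]
But $s(c+\nu)\ge n$ by the definition of~$k$, while $\kappa\ge0$ and $e>0$. This contradiction shows that the format is not identifiable.
\end{proof}

\begin{remark}
The hypothesis $a\ge4$ enters in Lemma~\ref{lem:numerics} and in inequality~(b). For $a=3$ the variety $\{f=0\}$ is a curve, and a transposition has age~$1/2$ on its powers. Then the hypersurface along which two summands collide can contribute with the opposite sign. This leaves room for the canonical form of format $(3,4,5)$.
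\end{remark}

\end{document}
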